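# Lagrangian capacity and the equivariant Euler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the minimal symplectic area of closed Lagrangians in Liouville domains by Gutt–Hutchings capacities over an arbitrary field. In characteristic zero, this extends the inequality of Faisal–Li to the largest class of manifolds for which it can hold. In characteristic two, it shows that every closed Lagrangian in the unit ball of dimension at least four has minimal area at most $1/2$. We also show that integral Lagrangian tori in a monotone toric manifold are monotone and intersect one another. These results settle two conjectures of Cieliebak–Mohnke.

## 1 Introduction

### 1.1 Background

All Lagrangians in this paper are closed and connected. For a Lagrangian $L$ in a symplectic manifold $(X^{2n},\omega)$, put
$$A_{\min}(L)=\inf\{\omega(\beta)\mid \beta\in\pi_2(X,L),\ \omega(\beta)>0\}\in[0,\infty].$$
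A Lagrangian torus is *extremal* if it maximizes $A_{\min}$ among the Lagrangian tori in $X$. A Lagrangian is *integral* if $\omega(\pi_2(X,L))\subset\mathbb Z$. The ellipsoid $E(a_1,\dots,a_n)=\{\sum\pi|z_j|^2/a_j\le1\}$ has *diagonal* $\delta=(\sum 1/a_j)^{-1}$, and $B^{2n}(1)=E(1,\dots,1)$.

Write $C_d(X;\mathbb K)$ for the $d$-th Gutt–Hutchings capacity [GH] of a Liouville domain $X$ over a field $\mathbb K$. The main theorem of Faisal–Li ([FL], Theorem 10) is the inequality
$$A_{\min}(L)\le\inf_{d\ge1}\frac{C_d(X;\mathbb R)}{d},\tag{1.1}$$
for $c_1(X)=0$ and $L$ oriented, Spin and aspherical. Their paper records two conjectures that it leaves open.

**Conjecture 1** ([CM], Remark 1.6). *For $n\ge2$, the supremum of $A_{\min}(L)$ over all Lagrangians $L\subset B^{2n}(1)$ is $1/2$.*

**Conjecture 2** ([CM], Conjecture 1.8). *The extremal Lagrangian tori in $\mathbb{CP}^n$ are exactly the monotone ones.*

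The closest earlier results are the following.

- Chekanov [Ch] bounds $A_{\min}$ by the displacement energy, which gives the bound $1$ in Conjecture 1. Zhou [Zho] obtains bounds in Liouville domains from a truncated Viterbo transfer. See [BC, Ca] for related work on Reeb chords.
- Cieliebak–Mohnke [CM] show that monotone tori in $\mathbb{CP}^n$ are extremal. Faisal [F1] proves the converse for $n=2$.
- Faisal–Li [FL] show that extremal tori in an ellipsoid lie on its boundary and meet the diagonal product torus.
- Faisal [F2] deduces that every integral aspherical Spin Lagrangian in a monotone toric manifold meets the monotone fibre.

### 1.2 Summary of results

Let $p$ be the characteristic of $\mathbb K$ if this is positive, and put $p=\infty$ otherwise. For a closed manifold $L$, define
$$\kappa(L;\mathbb K)=\#\{d\ge1\mid C_d(D^*L;\mathbb K)<\infty\}.$$
This number does not depend on the metric.

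**Theorem 3.** *Let $L$ be a Lagrangian in a Liouville domain $X$. If $p<\infty$, assume that $X$ is simply connected. Then for every integer $d>\kappa=\kappa(L;\mathbb K)$,*
$$\min\{d-\kappa,\ p\}\cdot A_{\min}(L)\le C_d(X;\mathbb K).$$

**Proposition 4.** *Let $L$ be a closed connected $n$-manifold.*

1. *If $L$ is aspherical, then $\kappa(L;\mathbb K)=0$.*
2. *If $L$ is oriented and Spin, and $[L]\ne0$ in $H_n(B\pi_1(L);\mathbb K)$, then $\kappa(L;\mathbb K)=0$.*
3. *For every $L$, we have $\kappa(L;\mathbb F_2)\le\lfloor n/2\rfloor$.*
4. *If $p$ is an odd prime, $n\ge2$, and $L$ is oriented and Spin with $b_1(L)>0$, then $\kappa(L;\mathbb F_p)\le(p-1)(n-2)/2$.*

The first consequence determines the exact range of (1.1).

**Corollary 5.** *Inequality (1.1) holds for all Lagrangian embeddings of a manifold $L$ into all Liouville domains if and only if $\kappa(L;\mathbb R)=0$. In particular it holds, with no condition on $c_1(X)$, for every aspherical $L$ and for every rationally essential oriented Spin $L$.*

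Positive characteristic reaches Lagrangians for which (1.1) is false.

**Corollary 6.** *Conjecture 1 holds.*

**Corollary 7.** *Let $n\ge2$. Every oriented Spin Lagrangian in a $2n$-dimensional ellipsoid of diagonal $\delta$ has $A_{\min}\le\frac n2\delta$. The constant $\frac n2$ is optimal for even $n$.*

The remaining results concern equality in (1.1).

**Theorem 8.** *Let $E$ be an ellipsoid of diagonal $\delta$.*

1. *Any two Lagrangians in $\partial E$ with $\kappa(\,\cdot\,;\mathbb R)=0$ and $A_{\min}=\delta$ intersect.*
2. *Every Lagrangian torus in $\partial E$ with $A_{\min}=\delta$ is monotone.*

By [FL], Corollaries 12 and 23, this applies to all extremal tori in $E$.

**Theorem 9.** *Let $(M,\omega)$ be a closed toric manifold with $[\omega]=c_1(M)$. Every integral Lagrangian torus in $M$ is monotone, and any two integral aspherical Lagrangians in $M$ intersect. In particular, Conjecture 2 holds for all $n$.*

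We do not decide whether (1.1) is sharp for every convex domain in $\mathbb C^n$.

Theorem 3 is proved by a Lusternik–Schnirelmann argument, without virtual techniques. The equivariant Floer homology supported on $L$ is concentrated at the multiples of $A_{\min}(L)$. The Euler class acts trivially at the positive multiples below the $p$-th, so each application of it lowers the action by at least $A_{\min}(L)$.

Several ingredients come from earlier work. Equivariant minimax near a Lagrangian goes back to Viterbo [Vi1], and Lusternik–Schnirelmann theory for symplectic homology is developed in [GG]. Lemma 11 is an equivariant instance of a known locality principle; compare [Gr]. The duality used for Theorem 8 is modelled on Givental's nonlinear Maslov index [Gi].

Section 2 deduces Theorem 3 from Proposition 10, whose proof is deferred to Section 4. Section 3 proves Proposition 4 and the corollaries. Theorems 8 and 9 are proved in Section 5, and Section 6 gives examples.

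## 2 Bounding the minimal area

We use $S^1$-equivariant Floer homology in the Borel model [BO, GH]. The action of a loop is $\int x^*\lambda-\int H(x)\,dt$. The differential decreases action, and $H\le H'$ induces a continuation map from $H$ to $H'$.

For a compact set $K$ in the completion $\widehat X$ and $a<b$, put
$$S^{(a,b)}(K)=\varinjlim_{H|_K<0}HF^{S^1,(a,b)}(H;\mathbb K).$$
Here only contractible orbits are used. The limit runs over autonomous Hamiltonians that are linear at infinity with admissible slope and do not have $a$ or $b$ as an action value. Floer homology is computed after a small perturbation. The limit is unchanged if $X$ is replaced by another domain with the same completion, since the two families of Hamiltonians interleave.

Cap product with the Euler class gives a locally nilpotent operator $u$. There are $u$-linear restriction maps $S^{(a,b)}(K)\to S^{(a,b)}(K')$ for $K'\subset K$. They commute with the $u$-linear long exact sequences
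$$\cdots\to S^{(a,b)}(K)\to S^{(a,c)}(K)\to S^{(b,c)}(K)\xrightarrow{\partial}S^{(a,b)}(K)\to\cdots.$$

A small Hamiltonian of small slope has equivariant Floer homology $H_{*+n}(X,\partial X)\otimes H_*(\mathbb{CP}^\infty)$. For $a<0<b$, let $e_d\in S^{(a,b)}(K)$ be the image of $[X]\otimes[\mathbb{CP}^{d-1}]$. These classes are preserved by restriction, and $ue_{d+1}=e_d$. By definition, $C_d(X;\mathbb K)$ is the infimum of those $b$ for which $e_d=0$ in $S^{(a,b)}(X)$. Hence
$$K\subset X\ \text{ and }\ e_d\ne0\in S^{(a,b)}(K)\quad\Longrightarrow\quad C_d(X;\mathbb K)\ge b.\tag{2.1}$$

**Proposition 10.** *In the setting of Theorem 3, suppose that $A=A_{\min}(L)>0$. Let $\Sigma=\omega(\pi_2(X,L))$, which is $A\mathbb Z$, or $\{0\}$ if $A=\infty$. For all sufficiently small $\varepsilon>0$:*

1. *$S^{(a,b)}(L)=0$ whenever $[a,b]\cap\Sigma=\emptyset$.*
2. *$e_d\ne0$ in $S^{(-\varepsilon,\varepsilon)}(L)$ for $d>\kappa$.*
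3. *If $A<\infty$, then $u=0$ on $S^{(jA-\varepsilon,jA+\varepsilon)}(L)$ for all integers $0<j<p$.*

*Proof of Theorem 3.* We may assume $A>0$. Put $m=\min\{d-\kappa,p\}$. Take $b\in(0,mA)\setminus\Sigma$ and a small $\varepsilon>0$. The interval $(\varepsilon,b)$ contains at most $m-1$ points of $\Sigma$. By (1), (3) and the exact sequences, $u^{m-1}$ annihilates $S^{(\varepsilon,b)}(L)$.

Suppose that $e_d=0$ in $S^{(-\varepsilon,b)}(L)$. Then $e_d=\partial y$ in $S^{(-\varepsilon,\varepsilon)}(L)$ for some $y\in S^{(\varepsilon,b)}(L)$. Therefore
$$e_{d-m+1}=u^{m-1}e_d=\partial(u^{m-1}y)=0.$$
Since $d-m+1>\kappa$, this contradicts (2). As $\varepsilon$ can be arbitrarily small, we have shown that
$$e_d\neq0\in S^{(a,b)}(L)\qquad\text{for all }a<0\text{ and }b\in(0,mA)\setminus\Sigma.\tag{2.2}$$
Now apply (2.1) and let $b\to mA$. ∎

## 3 Proofs of the corollaries

For a closed $\mathbb K$-oriented manifold $Y$, let $[Y]_j\in H^{S^1}_*(\mathcal LY;\mathbb K)$ be the image of $[Y]\times[\mathbb{CP}^j]$ under the inclusion of constant loops. We use Viterbo's theorem [Vi2, AS, Ab, Zha] in two forms.

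- **(V1)** The non-equivariant group $SH_*(T^*L)$ is the homology of $\mathcal LL$ with coefficients in a rank one local system, which is trivial if $L$ is oriented and Spin. The isomorphism respects free homotopy classes and identifies the map from the low action part with the inclusion of constant loops.
- **(V2)** If $L$ is oriented and Spin, or if $p=2$, there is a map $SH^{S^1}_*(T^*L)\to H_*^{S^1}(\mathcal LL)$ sending $e_{j+1}$ to $\pm[L]_j$. It evaluates the boundary loops of Floer half-cylinders ending on the zero section.

Note that $\kappa\le j$ if and only if $e_{j+1}\ne0$ in $SH^{S^1}(T^*L)$.

*Proof of Proposition 4.* (1) The constant loops are homotopy equivalent to the contractible component of $\mathcal LL$. By (V1), the contractible part of positive symplectic homology vanishes. Its equivariant version then vanishes too, by the Gysin sequence and the local nilpotence of $u$. So $e_1\ne0$.

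(2) Let $\pi=\pi_1(L)$. The inclusion of $B\pi$ into the contractible component of $\mathcal LB\pi$ is an equivariant map and a homotopy equivalence. That component therefore has equivariant homology $H_*(B\pi)\otimes H_*(\mathbb{CP}^\infty)$, in which $[L]_0$ has non-zero image. Apply (V2).

(3) We prove that for every prime $p$ and every closed $\mathbb F_p$-oriented $m$-manifold $Y$,
$$[Y]_j\ne0\quad\text{whenever}\quad 2j+1\ge(p-1)m.\tag{3.1}$$
The transfer $H^{S^1}_*(\mathcal LY)\to H^{\mathbb Z/p}_{*+1}(\mathcal LY)$ sends $[Y]_j$ to the image of $[Y]\times[S^{2j+1}/(\mathbb Z/p)]$. The second factor generates $H_{2j+1}(B\mathbb Z/p;\mathbb F_p)$. Evaluation at $p$ equally spaced times is a $\mathbb Z/p$-map $\mathcal LY\to Y^p$ taking the constant loops to the diagonal.

Consider the equivariant Thom class of a diagonal point in $Y^p$. Its restriction to the diagonal is the generator of $H^m(Y)$ times $\chi^m$, where $\chi\in H^{p-1}(B\mathbb Z/p;\mathbb F_p)$ is the Euler class of the reduced regular representation. Every class in $H^*(B\mathbb Z/p;\mathbb F_p)$ of degree at least $(p-1)m$ is a multiple of $\chi^m$. So a multiple of the Thom class pairs non-trivially with the transfer of $[Y]_j$. This proves (3.1). The case $p=2$, together with (V2), gives (3).

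(4) For $n=2$, use (1). Otherwise put $m=n-1\ge2$, and let $j$ be minimal with $[S^m]_j\ne0$. Then $u[S^m]_j=0$. By the Gysin sequence, $[S^m]_j$ comes from a class in $H_{m+2j}(\mathcal LS^m;\mathbb F_p)$ that is not in the image of the BV operator $\Delta$.

We recall Menichi's computation [Me]. In degrees $m+2j$ with $j\ge0$, loop homology is spanned by the powers of one class $v$. For odd $m$, the class $v^k$ has degree $m+k(m-1)$, and $(k+1)v^k\in\operatorname{im}\Delta$. For even $m$, it has degree $m+2k(m-1)$, and $(2k+1)v^k\in\operatorname{im}\Delta$.

In both cases it follows that $2j=(lp-1)(m-1)$ for some $l\ge1$. By (3.1), $2j\le(p-1)m<(2p-1)(m-1)$. Hence $l=1$ and $2j=(p-1)(n-2)$.

Choose a map $L\to S^1$ of degree one on some embedded loop. The normal bundle of this loop is trivial, so the Pontryagin–Thom construction gives a map $L\to S^{n-1}$. Together they form a degree one map $L\to S^1\times S^{n-1}$. It sends $[L]_j$ to $[S^1]\times[S^{n-1}]_j$. This class is non-zero, because the contractible loops in $S^1$ retract equivariantly onto the constant ones. Apply (V2). ∎

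*Proof of Corollary 5.* If $\kappa=0$, then (1.1) is Theorem 3. If $\kappa>0$, then $C_1(D^*L;\mathbb R)<\infty$, whereas the zero section has $A_{\min}=\infty$. The last assertion follows from Proposition 4. ∎

Let $M_d$ be the $d$-th smallest positive integer multiple of $a_1,\dots,a_n$, counted with repetitions. Over every field,
$$C_d(E(a_1,\dots,a_n);\mathbb K)\le M_d\le(d+n)\delta.\tag{3.2}$$
For the first inequality we may assume, by continuity, that the ellipsoid is irrational. Its orbit of action $M_j$ then contributes generators only in degrees at least $n-1+2j$. Since $SH^{S^1}(E)=0$, the class $e_d$ has a primitive of degree $n-1+2d$, and this primitive has action at most $M_d$. The second inequality follows from $\sum_j\lfloor x/a_j\rfloor\ge x/\delta-n$.

*Proof of Corollary 6.* Let $L\subset B^{2n}(1)$. By Theorem 3 and Proposition 4(3), $A_{\min}(L)$ is finite, so $b_1(L)>0$. If $n=2$, then $L$ is therefore aspherical and $\kappa(L;\mathbb F_2)=0$. If $n\ge3$, then $\kappa(L;\mathbb F_2)\le\lfloor n/2\rfloor\le n-2$. In both cases Theorem 3 with $d=n$ gives
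$$2A_{\min}(L)\le C_n(B^{2n}(1);\mathbb F_2)\le1.$$
Equality is attained in Section 6. ∎

*Proof of Corollary 7.* As above, $b_1(L)>0$. For an odd prime $p$, take $d=\kappa(L;\mathbb F_p)+p$. Proposition 4(4) gives $d\le pn/2$. By Theorem 3 and (3.2), $pA_{\min}(L)\le(pn/2+n)\delta$. Let $p\to\infty$. Optimality is shown in Section 6. ∎

## 4 Proof of Proposition 10

Fix a Weinstein neighbourhood of $L$ in $\widehat X$, and scale the metric so that it contains $D_3^*L$. Put $\theta=[\lambda|_L]$. Let $\Gamma$ be the set of free homotopy classes of loops in $L$ that are contractible in $X$. Then $\theta(\Gamma)=\Sigma$.

For $K\subset T^*L$, define $T_\gamma^{(a,b)}(K)$ in the same way as $S^{(a,b)}(K)$, but in $(T^*L,\lambda_{\rm can})$ and with orbits in the class $\gamma$.

**Lemma 11.** *There is $\hbar>0$ such that for all compact $K\subset\operatorname{int}D_1^*L$ and all $0<b-a<\hbar$,*
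$$S^{(a,b)}(K)\cong\bigoplus_{\gamma\in\Gamma}T_\gamma^{(a-\theta(\gamma),\,b-\theta(\gamma))}(K).$$
*This isomorphism commutes with $u$ and with restriction. For $K=L$ and a sufficiently small window $(-\varepsilon,\varepsilon)$, it preserves the classes $e_d$.*

*Proof.* Fix a compatible almost complex structure on the shell $D_3^*L\setminus\operatorname{int}D_1^*L$. By the monotonicity lemma, there is $\hbar>0$ such that every holomorphic curve crossing the shell has area at least $2\hbar$.

In both $\widehat X$ and $T^*L$, consider Hamiltonians of the following form. They are negative on $K$. Outside $D_1^*L$ they equal a constant $C$ until they reach the cylindrical end beyond $D_3^*L$, where they are radial, convex and eventually linear. Measure action in $T^*L$ after adding $\theta(\gamma)$ on the class $\gamma$. The two actions then agree for loops in $D_3^*L$.

If $C$ is large compared with the slope, all orbits outside $\operatorname{int}D_1^*L$ have action less than $a$. Such Hamiltonians are cofinal on both sides. We choose them to agree on $D_3^*L$, so that the generators in the window coincide.

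Take the almost complex structures to agree on $D_3^*L$ and to equal the fixed one on the shell. All perturbations needed for the window, including the dependence on the Borel parameter, can be made small and supported in $\operatorname{int}D_1^*L$.

A Floer cylinder or monotone continuation cylinder between generators in the window then has energy less than $2\hbar$. It is holomorphic on the shell, so it cannot leave $D_3^*L$. Thus the moduli spaces defining the differentials, the operator $u$ and the continuation maps coincide, together with their linearized operators and orientations. Passing to the limit gives the isomorphism.

For small $\varepsilon$, the family for $K=L$ contains a Hamiltonian of small slope which is $C^2$-small on $D_3^*L$ and increases radially from $-\varepsilon/2$ to $C=2\varepsilon$. Its homology in the window $(-\varepsilon,\varepsilon)$ is the Morse homology $H_{*+n}(D^*L,\partial D^*L)\otimes H_*(\mathbb{CP}^\infty)$. On both sides, $e_d$ is represented by $[D^*L]\otimes[\mathbb{CP}^{d-1}]$. ∎

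**Lemma 12.** *If $\alpha\in H^1(L;\mathbb Z)$ and $k=\alpha(\gamma)$, then $ku=0$ on $SH_\gamma^{S^1}(T^*L)$.*

*Proof.* We may assume $k>0$. Represent $\alpha$ by a map $g:T^*L\to\mathbb R/\mathbb Z$. For a loop $x$ in the class $\gamma$, write $g(x(t))=kt+f(t)$, where $f$ is real-valued, periodic and unique up to an integer. Then $\phi(x)=\exp(2\pi i\int_0^1f)$ satisfies
$$\phi(x(\cdot+\tau))=e^{2\pi ik\tau}\phi(x).$$
So the pullback of $\mathcal O(k)\to\mathbb{CP}^N$ to the Borel space $\mathcal B=S^{2N+1}\times_{S^1}\mathcal L_\gamma(T^*L)$ has a nowhere vanishing section.

Fix $N$ and a Hamiltonian. The equivariant Floer complex counts trajectories in $\mathcal B$. A generic section of a complex line bundle on $\mathcal B$ defines the cap product with its Euler class, by counting the parametrized trajectories that lie in its zero set at time $0$. A generic path of sections gives a chain homotopy.

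For $\mathcal O(1)$ this cap product is $u$. For $\mathcal O(k)$, a product of $k$ generic linear forms gives $ku$, while the nowhere vanishing section gives $0$. Hence $ku=0$ on homology. Now pass to the limit. ∎

*Proof of Proposition 10.* Consider convex radial Hamiltonians on $T^*L$ which equal $-\eta$ near $L$ and reach their final slope $\sigma$ before radius $\eta/\sigma$. As $\eta\to0$ and $\sigma\to\infty$, they are cofinal for $K=L$, and all their actions lie in $[\eta,2\eta]$. So for $a,b\ne0$, the group $T_\gamma^{(a,b)}(L)$ is $SH_\gamma^{S^1}(T^*L)$ if $a<0<b$, and zero otherwise.

For $a,b\notin\Sigma$ with $b-a<\hbar$, Lemma 11 therefore gives
$$S^{(a,b)}(L)\cong\bigoplus_{\gamma\in\Gamma,\ a<\theta(\gamma)<b}SH^{S^1}_\gamma(T^*L).$$
Part (1) follows by subdividing the window, and (2) follows from the definition of $\kappa$.

For (3), let $\theta(\gamma)=jA$ with $0<j<p$. If $p=\infty$, some integral class $\alpha$ is non-zero on $\gamma$, because the real class $\theta$ is. If $p<\infty$, then $X$ is simply connected, so $\alpha=\theta/A$ is integral and $\alpha(\gamma)=j$. In both cases $\alpha(\gamma)$ is invertible in $\mathbb K$, and Lemma 12 applies. ∎

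## 5 Extremal Lagrangians

In this section $\mathbb K=\mathbb R$. Call a compact set $K\subset\mathbb C^n$ *large* if $C_d(X)\ge d-1$ for every $d$ and every star-shaped domain $X\supset K$. By Corollary 5, a Lagrangian with $\kappa=0$ and $A_{\min}\ge1$ is large.

We first push a non-monotone Lagrangian off itself while keeping it large. We then show that large invariant subsets of the boundary of a rational ellipsoid of diagonal $1$ must intersect.

### 5.1 Deforming a non-monotone Lagrangian

**Proposition 13.** *Let $L\subset\mathbb C^n$ be an integral, oriented, Spin, aspherical Lagrangian with Liouville class $\theta$ and Maslov class $\mu$. Suppose that $\theta-\mu/2$ is represented by $\xi=dg$ for a submersion $g:L\to\mathbb R/\mathbb Z$. Then, in any Weinstein neighbourhood, the graph $L_s$ of $s\xi$ is large for all sufficiently small $s\ge0$.*

*Proof.* Choose $0<s_0<1/(2n)$ such that $L_s\subset\operatorname{int}D_1^*L$ for $0\le s\le s_0$. For a compact interval $I\subset[0,s_0]$, possibly a point, put $K_I=\bigcup_{s\in I}L_s$.

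*Step 1: the local groups.* We claim that, compatibly with restriction,
$$T_\gamma^{(a,b)}(K_I)=\begin{cases}SH^{S^1}_\gamma(T^*L)&\text{if }a\le\max_{s\in I}s\,\xi(\gamma)<b,\\0&\text{otherwise.}\end{cases}\tag{5.1}$$
We use the filtered form of (V1); see [AS]. For fibrewise convex Hamiltonians, it identifies the action filtration with the sublevel filtration of the Legendre dual functional, and monotone continuation maps with inclusions. Take the limit over convex Hamiltonians negative on $K_I$. The non-equivariant version of $T_\gamma^{(a,b)}(K_I)$ becomes $H_*(\{\ell<b\},\{\ell<a\})$, where
$$\ell(q)=\int_0^1\max_{s\in I}s\,\xi(\dot q)\,dt,\qquad q\in\mathcal L_\gamma L.$$

Deform $g\circ q$ linearly to the constant speed loop with the same mean. Lift this deformation to $L$ using the flow of a vector field on which $\xi=1$. By convexity, $\ell$ does not increase, and it ends at its minimum $\max_{s\in I}s\,\xi(\gamma)$. Hence every non-empty sublevel set includes into $\mathcal L_\gamma L$ as a homotopy equivalence.

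This gives the vanishing in (5.1) non-equivariantly, and then equivariantly by the Gysin sequence. The other case follows by comparison with the window $(-\infty,\infty)$.

*Step 2: the relevant actions.* Fix $d$, and let $k=n+2d-2$ be the degree of $e_d$. We determine the classes $\gamma$ that can contribute to Lemma 11 in degrees $k-1,k,k+1$. On $L_s$, the class $\gamma$ has action $\theta(\gamma)+s\xi(\gamma)$. This is zero if $\gamma$ vanishes in $H_1(L;\mathbb R)$.

Otherwise, Lemma 12 and the Gysin sequence show that $SH_\gamma^{S^1}(T^*L)$ is a quotient of $H_*(\mathcal L_\gamma L)$. Since $L$ is aspherical, $\mathcal L_\gamma L$ is homotopy equivalent to a covering space of $L$. So this group lies in degrees $0,\dots,n$. Passing from the grading of $T^*L$ to that of $\mathbb C^n$ adds $\mu(\gamma)$.

A contributing class of this kind therefore has $\mu(\gamma)/2=d+r$ with $r\in\mathbb Z$ and $|r|\le n$. With $t=\theta(\gamma)\in\mathbb Z$, its action is
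$$f_{t,r}(s)=(1+s)t-s(d+r).$$
Let $\mathcal F$ consist of all these functions $f_{t,r}$ and the zero function. Only finitely many of them take a value in a given bounded set over $[0,s_0]$. Put
$$a(s)=-\tfrac{1+s}2-sd<0,\qquad b(s)=d-\tfrac{1+s}2>0.$$
Then
$$f_{t,r}-a=(1+s)(t+\tfrac12)-sr,\qquad f_{t,r}-b=(1+s)(t-d+\tfrac12)-sr.$$
Since $|sr|<1/2$, no function in $\mathcal F$ meets $a$ or $b$.

*Step 3: local constancy.* Fix $s_*\in[0,s_0]$. Divide $(a(s_*),b(s_*))$ into windows shorter than $\hbar$ whose endpoints avoid the values of $\mathcal F$ at $s_*$. They still avoid the values of $\mathcal F$ over a sufficiently small compact interval $I$ that is a neighbourhood of $s_*$ in $[0,s_0]$.

Let $s\in I$. By Lemma 11 and (5.1), restriction from $K_I$ to $L_s$ is an isomorphism in degrees $k-1,k,k+1$ in each small window. By the four lemma, the property of being injective in degree $k-1$, bijective in degree $k$ and surjective in degree $k+1$ passes to unions of adjacent windows. Therefore
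$$S_k^{(a(s_*),b(s_*))}(K_I)\cong S_k^{(a(s_*),b(s_*))}(L_s)\cong S_k^{(a(s),b(s))}(L_s).$$
The second isomorphism holds for small $I$, because moving the endpoints crosses no value of $\mathcal F$. Both isomorphisms preserve $e_d$.

Thus the vanishing of $e_d\in S^{(a(s),b(s))}(L_s)$ is independent of $s\in[0,s_0]$. At $s=0$ the class is non-zero, by (2.2) and $A_{\min}(L)\ge1$. By (2.1), every star-shaped $X\supset L_s$ has $C_d(X)\ge b(s)\ge d-1$. ∎

### 5.2 Large invariant sets intersect

For $w\in\mathbb R^n$, put $Q_w=\pi\sum w_j|z_j|^2$ and $|w|=\sum w_j$. If all $w_j>0$, the ellipsoid $E_w=\{Q_w\le|w|\}$ has diagonal $1$. In this subsection $w\in\mathbb Z_{>0}^n$ and $Q=Q_w$. The flow of $Q$ is the circle action $R_tz=(e^{2\pi iw_jt}z_j)_j$.

**Proposition 14.** *Any two large $R$-invariant compact subsets of $\partial E_w$ intersect.*

For a space $B$ with a circle action, the Fadell–Rabinowitz index [FR] is the least $j$ with $u^j=0$ in $H^*_{S^1}(B;\mathbb R)$. It is monotone under equivariant maps and subadditive under open covers. If $U$ is a unitary representation with no zero weight, the Thom isomorphism gives
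$$\operatorname{ind}S(U)=\dim_{\mathbb C}U,\qquad\operatorname{ind}(B*S(U))=\operatorname{ind}B+\dim_{\mathbb C}U.\tag{5.2}$$

For a loop $x=\sum x_ke^{2\pi ikt}$, put $\mathsf a(x)=\int x^*\lambda_{\rm std}=\pi\sum k|x_k|^2$. We use the following result of Matijević, which builds on [AK].

**Theorem** ([Ma], Theorem A). *Let $H:\mathbb C^n\to\mathbb R$ be positively $2$-homogeneous, strongly convex and smooth away from $0$, with Fenchel conjugate $H^*$. Then $C_d(\{H\le1\})$ is the infimum of those $\rho$ for which*
$$\Big\{x\in H^1(S^1;\mathbb C^n)\ \Big|\ \textstyle\int x=0,\ \mathsf a(x)=1,\ \int H^*(-i\dot x)<\rho\Big\}$$
*has index at least $d$ with respect to time shift.*

The proof in [Ma] is written over $\mathbb F_2$, and the theorem is stated there to hold over every field. We use it over $\mathbb R$, for which only signs have to be added. The comparison map counts half-cylinders whose boundary lies in a finite-dimensional unstable manifold, modulo the non-positive Fourier modes. These modes form a complex subspace. So the moduli spaces are coherently oriented by the unstable manifolds and the orientation lines of the orbits, and the map is triangular with diagonal entries $\pm1$.

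**Lemma 15.** *Let $T^2$ act smoothly on a compact manifold $B$, possibly with boundary. Write $\operatorname{ind}_mB$ for its index with respect to the circle $G_m=\{(\tau,m\tau)\}$. For each $j$, the condition $\operatorname{ind}_mB\le j$ either holds for all but finitely many $m\in\mathbb Z$, or fails for all but finitely many.*

*Proof.* The ring $H^*_{G_m}(B)$ is computed by the Cartan complex $(\Omega(B)^{T^2}[u],\,d-u\iota_m)$. The contraction $\iota_m$ depends affinely on $m$.

Choose a linear deformation retraction of $(\Omega(B)^{T^2},d)$ onto $H^*(B)$. The homological perturbation lemma transfers the differential to a $u$-linear differential $D_m$ on $H^*(B)[u]$. The perturbation series is finite by form degree, so the entries of $D_m$ are polynomials in $m$. The comparison map preserves $1$, since $\iota_m1=0$.

The condition is now $u^j\in\operatorname{im}D_m$. This is an equality between the ranks of two finite matrices with polynomial entries. Both ranks are constant outside a finite set of $m$. ∎

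*Proof of Proposition 14.* Suppose that $K_+$ and $K_-$ are disjoint, large and invariant. Choose a smooth invariant function $f:\partial E_w\to[-4,4]$ with $f=\mp4$ on $K_\pm$. Extend it to be constant on rays, and put $F=fQ$. Then $\nabla F$ is Lipschitz, with constant $\Lambda$ say. For large integers $m$, the functions
$$H_\pm=mQ\pm F$$
are strongly convex, and $H_\pm=(m-4)|w|$ on $K_\pm$. Since $K_\pm$ is large, scaling gives
$$d-1\le(m-4)|w|\;C_d(\{H_\pm\le1\})\qquad\text{for all }d.\tag{5.3}$$
We will contradict this by bounding these capacities from above.

*Step 1: a reduction independent of $m$.* On $H^{1/2}(S^1;\mathbb C^n)$ consider
$$\Phi_F(y)=\mathsf a(y)-\int F(y).$$
It is invariant under the torus $T^2$ whose first factor acts by time shift and whose second acts by $R$. Fix an integer $N>\Lambda/\pi$. Split the space as $\mathcal H_-\oplus V\oplus\mathcal H_+$, according to the Fourier modes $k<-N$, $|k|\le N$ and $k>N$.

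The functional $\Phi_F$ is strongly concave along $\mathcal H_-$ and strongly convex along $\mathcal H_+$. As in [AZ], each $v\in V$ therefore determines a unique saddle point $v+y_+(v)+y_-(v)$. It depends continuously, equivariantly and positively homogeneously on $v$. Its value $\varphi_F(v)$ is invariant and $2$-homogeneous, and
$$\Phi_F(v+y_+(v)+y')\le\varphi_F(v)\qquad\text{for all }y'\in\mathcal H_-.\tag{5.4}$$

Put $\check y(t)=y(-t)$. Then $\Phi_{-F}(y)=-\Phi_F(\check y)$, and hence
$$\varphi_{-F}(v)=-\varphi_F(\check v).\tag{5.5}$$
Time reversal exchanges the actions of $G_m$ and $G_{-m}$. Below, $\|\cdot\|$ is the $L^2$-norm and $S(V)$ is its unit sphere.

*Step 2: an upper bound.* Let $B\subset S(V)$ be compact and $T^2$-invariant, with $\varphi_F\le1$ on $B$. We claim that for large $m$,
$$C_d(\{H_+\le1\})\le\frac{m-4}{m-5}\qquad\text{for}\quad d=\operatorname{ind}_mB+m|w|-n(N+1).\tag{5.6}$$

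Write $\mathcal H_-=U\oplus W$. In the $j$-th coordinate, $U$ consists of the modes $-mw_j<k<-N$, and $W$ consists of the modes $k\le-mw_j$. The weights $k+mw_j$ of $G_m$ on $U$ are non-zero, and $\dim_{\mathbb C}U=m|w|-n(N+1)$. By (5.2), the join $B*S(U)\subset S(V\oplus U)$ has index $d$ for $G_m$.

For $(v,\zeta)$ in this join, let $y$ be the unique maximizer of $\Phi_F$ on $v+y_+(v)+\zeta+W$. Then $y\ne0$, and (5.4) gives $\Phi_F(y)\le\|v\|^2\le\|y\|^2$.

Put $z(t)=R_{mt}y(t)$ and $h=\int H_+(z)$. Since $\mathsf a(z)=\mathsf a(y)+m\int Q(y)$, we have $\mathsf a(z)-h=\Phi_F(y)$. Also $h\ge(m-4)\|y\|^2>0$. Thus
$$\mathsf a(z)\le h+\frac h{m-4}.$$

The map $y\mapsto z$ takes $W$ onto the non-positive modes. By criticality along $W$, the functions $\nabla H_+(z)$ and $-i\dot z$ have the same Fourier coefficients for $k\le0$. In particular $\nabla H_+(z)$ has mean zero, so there is a unique mean zero loop $x\in H^1$ with $-i\dot x=\nabla H_+(z)$.

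The loop $x-z$ has no negative modes. Using Euler's identity, we get
$$0\le\mathsf a(x-z)=\mathsf a(x)+\mathsf a(z)-\int\langle-i\dot x,z\rangle=\mathsf a(x)+\mathsf a(z)-2h.$$
So $\mathsf a(x)\ge h\,\frac{m-5}{m-4}>0$. Homogeneity also gives $H_+^*(\nabla H_+(z))=H_+(z)$, and hence $\int H_+^*(-i\dot x)=h$.

The map $(v,\zeta)\mapsto x/\sqrt{\mathsf a(x)}$ is continuous and intertwines $G_m$ with time shift. On its image, the dual functional is at most $\frac{m-4}{m-5}$. Monotonicity of the index and Matijević's theorem now give (5.6). The same argument applies to $-F$ and $H_-$.

*Step 3: duality.* Choose a smooth invariant function $\psi$ on $S(V)$ with $|\psi-\varphi_F|<1$ and with $0$ as a regular value. Put $B_+=\{\psi\le0\}$ and $B_-=\{\psi\ge0\}$. These manifolds do not depend on $m$.

For $|m|>N$, the circle $G_m$ has no zero weight on $V$. So the indices of $B_\pm$ are at most $\dim_{\mathbb C}V=n(2N+1)$. Lemma 15 then gives $\operatorname{ind}_{-m}B_-=\operatorname{ind}_mB_-$ for all large $m$. By subadditivity, applied to collar neighbourhoods,
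$$\operatorname{ind}_mB_++\operatorname{ind}_m\check B_-=\operatorname{ind}_mB_++\operatorname{ind}_mB_-\ge n(2N+1).$$

We have $\varphi_F\le1$ on $B_+$, and $\varphi_{-F}\le1$ on $\check B_-$ by (5.5). Step 2 therefore gives integers $d_\pm$ with
$$d_++d_-\ge2m|w|-n,\qquad C_{d_\pm}(\{H_\pm\le1\})\le\frac{m-4}{m-5}.$$
By (5.3), for $m\ge6$,
$$d_\pm-1\le|w|\frac{(m-4)^2}{m-5}\le|w|(m-2).$$
Adding the two inequalities gives $4|w|\le n+2$. This is impossible, since $|w|\ge n\ge1$. ∎

### 5.3 Completion of the proofs

**Lemma 16.** *Let $w\in\mathbb Z^n_{>0}$, and let $L\subset\partial E_w$ be an integral, oriented, Spin, aspherical Lagrangian. Then $\theta-\mu/2$ is not represented by an $R$-invariant submersion $L\to\mathbb R/\mathbb Z$.*

*Proof.* A Lagrangian in a level set of $Q$ is $R$-invariant. Suppose that $g$ is such a submersion, and take an equivariant Weinstein neighbourhood. In it, $Q-|w|$ is the pairing of a covector with the generator of $R$ on $L$. This pairing vanishes on $s\,dg$, so $L_s$ lies in $\partial E_w$ and is invariant.

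For small $s>0$, the Lagrangians $L$ and $L_s$ are disjoint, and both are large by Proposition 13. This contradicts Proposition 14. ∎

*Proof of Theorem 8.* Rescale so that $\delta=1$, and write $E=E_b$ with $b\in\mathbb R^n_{>0}$. We first reduce to integer weights. The closure of the flow of $Q_b$ is a torus, whose Lie algebra $\mathfrak t\subset\mathbb R^n$ is a rational subspace containing $b$.

Let $L\subset\partial E$ have $\kappa=0$ and $A_{\min}=1$. It is invariant under this torus, so $Q_w$ is constant on $L$ for every $w\in\mathfrak t$. By Corollary 5 and (3.2), every ellipsoid containing $L$ has diagonal at least $1$. Hence the linear function $w\mapsto Q_w|_L-|w|$ on $\mathfrak t$ is non-negative near $b$. It vanishes at $b$, so it vanishes identically. Fix $w\in\mathfrak t\cap\mathbb Z^n_{>0}$. Then every such $L$ lies in $\partial E_w$, and (1) follows from Proposition 14.

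For (2), let $L$ be a torus and suppose that $\theta-\mu/2\ne0$. This integral class is represented by a submersion $g_0:L\to\mathbb R/\mathbb Z$. It vanishes on the $R$-orbits, which have area $|w|$ and Maslov index $2|w|$.

Let $L'\subset\partial E_{(w,1)}$ be the product of $L$ with the circle of area $1$, parametrized by $t\in\mathbb R/\mathbb Z$. Then $g(q,t)=g_0(R_{-t}q)$ is an invariant submersion on $L'$. Its class restricts to $\theta-\mu/2$ on $L$ and to zero on the circle. So it represents the class $\theta-\mu/2$ of $L'$, contradicting Lemma 16. ∎

*Proof of Theorem 9.* We lift to an ellipsoid as in [F2], Section 3. Write the moment polytope as $\{x\mid1+\langle x,v_j\rangle\ge0,\ 1\le j\le l\}$. The Delzant construction gives a principal torus bundle $Z\to M$ with $Z\subset\mathbb C^l$ simply connected. On $Z$, the form $\omega_{\rm std}$ is the pullback of $\omega$, and $\pi|z_j|^2=1+\langle x,v_j\rangle$.

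Since the polytope is bounded, there are positive integers $w_j$ with $\sum w_jv_j=0$. Then $Z\subset\partial E_w$, and $R$ acts through the structure group of the bundle.

Let $\bar L\subset M$ be integral and aspherical. Its preimage $L\subset Z$ is an aspherical Lagrangian in $\mathbb C^l$. Every loop in $L$ bounds a disc in $Z$, and projection preserves the area of this disc. It also preserves the Maslov index, because along $Z$ the pair $(T\mathbb C^l,TL)$ is the pullback of $(TM,T\bar L)$ plus a trivial pair. So $L$ is integral, and hence large. Proposition 14 now gives the intersection statement.

Suppose that $\bar L$ is a torus. The integer-valued homomorphism $\omega-\mu/2$ on $\pi_2(M,\bar L)$ vanishes on spheres. Since $M$ is simply connected, it descends to a class in $H^1(\bar L;\mathbb Z)$. If this class were non-zero, it would be represented by a submersion $\bar L\to\mathbb R/\mathbb Z$. Its pullback to the parallelizable manifold $L$ would contradict Lemma 16. Hence $\omega=\mu/2$, and $\bar L$ is monotone.

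Finally, normalize $\mathbb{CP}^n$ so that $[\omega]=c_1$. By [CM], its extremal tori are those with $A_{\min}=1$, and its monotone tori are extremal. Extremal tori are thus integral, and Conjecture 2 follows. ∎

## 6 Examples

**The ball.** For $n\ge2$, let
$$L=\{e^{i\vartheta}x\mid x\in\mathbb R^n,\ \pi|x|^2=1,\ \vartheta\in\mathbb R\}\subset\partial B^{2n}(1).$$
The angle $\vartheta$ is a fibration over $\mathbb R/\pi\mathbb Z$ with connected fibres, and $\lambda_{\rm std}|_L=d\vartheta/2\pi$. So this well-known Lagrangian has $A_{\min}=1/2$, which completes the proof of Corollary 6. For $n\ge3$ it violates (1.1).

**Ellipsoids.** For even $n$ and $A>0$, let
$$L=\{(z,e^{i\vartheta}\bar z)\mid z\in\mathbb C^{n/2},\ \pi|z|^2=A,\ \vartheta\in\mathbb R/2\pi\mathbb Z\}\cong S^{n-1}\times S^1.$$
Here $\lambda_{\rm std}|_L=A\,d\vartheta/2\pi$, so $L$ is an oriented Spin Lagrangian with $A_{\min}=A$. For $A=(1/a+1/b)^{-1}$ it lies in $E(a,\dots,a,b,\dots,b)$, where each parameter occurs $n/2$ times. This ellipsoid has $\frac n2\delta=A$, so Corollary 7 is sharp for all $a,b>0$.

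**New cases of (1.1).** Corollary 5 applies to all non-orientable Lagrangian surfaces in $\mathbb C^2$. It also applies to $Y\#(S^1\times S^2)$ for every closed oriented aspherical $3$-manifold $Y$. These manifolds are rationally essential and Spin but not aspherical, and they admit Lagrangian embeddings in $\mathbb C^3$ by [EEMS].
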